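# Patterson's conjecture with a power saving

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sum of the normalized cubic Gauss sums over Eisenstein primes of norm at most $X$ satisfies Patterson's asymptotic formula with error $O(X^{5/6-\delta})$, for an absolute $\delta>0$. To our knowledge, no power saving was known even under the generalized Riemann hypothesis. The proof uses the quasi-Riemann hypothesis over $\mathbb Q(\sqrt{-3})$, together with the Gauss sum identity behind its proof.

## 1. Introduction

Let $\mathcal O=\mathbb Z[\omega]$ with $\omega=\exp(2\pi i/3)$. Put $N(z)=|z|^2$ and $\check e(z)=\exp(2\pi i(z+\bar z))$. Call $n\in\mathcal O$ *primary* if $n\equiv1\pmod 3$. For such $n$, let $\chi_n(k)=(k/n)_3$ and
$$\gamma(n)=\frac1{|n|}\sum_{x\bmod n}\chi_n(x)\check e(x/n).$$
The letter $\varpi$ denotes a primary prime, and
$$c_*=\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}.$$

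In 1846 Kummer observed a bias in the sums $S_p=\sum_{x\bmod p}\exp(2\pi ix^3/p)$. If $p=\varpi\bar\varpi$, then $S_p/\sqrt p=\gamma(\varpi)+\gamma(\bar\varpi)$. Patterson [P2] conjectured that
$$\sum_{N(\varpi)\le X}\gamma(\varpi)\sim\frac65c_*\frac{X^{5/6}}{\log X}.$$

The previous results are as follows.

* Heath-Brown and Patterson [HBP] proved that the $\gamma(\varpi)$ are equidistributed on the unit circle.
* Heath-Brown [HB] bounded the sum by $O(X^{5/6+\varepsilon})$. He also stated the conjecture in a refined form, with a square-root error term.
* Dunn and Radziwiłł [DR] proved a smoothed form of the asymptotic under GRH for Hecke $L$-functions over $\mathbb Q(\omega)$. They remark that their method can save roughly one power of $\log X$.
* An unconditional proof of the asymptotic was announced by OpenAI [O1].

The obstruction to a power saving is identified in [DR, §1.5]. It is the sum of $\gamma(abc)$ with all three variables of norm about $X^{1/3}$. They write: "Bounding these sums with a power-saving presents a real challenge that we do not know how to solve."

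**Theorem.** *There is an absolute constant $\delta>0$ such that*
$$\sum_{N(\varpi)\le X}\gamma(\varpi)\log N(\varpi)=\frac65c_*X^{5/6}+O(X^{5/6-\delta}).$$

Inert primes contribute $O(X^{1/2})$, so partial summation gives the following.

**Corollary.** *We have*
$$\sum_{\substack{p\le X\\ p\equiv1\ (3)}}\frac{S_p}{\sqrt p}=c_*\int_2^X\frac{du}{u^{1/6}\log u}+O(X^{5/6-\delta}).$$
*The series $\sum_\varpi\gamma(\varpi)\log N(\varpi)\,N(\varpi)^{-s}$ continues holomorphically to $\Re s>5/6-\delta$, apart from a simple pole at $5/6$ with residue $c_*$.*

Our $\delta$ is very small, and we have not optimized it. For smooth sums we obtain $\delta=10^{-9}$. The square-root error term remains open.

**Method.** The proof of the quasi-Riemann hypothesis [O2], refined by Liu [L], rests on an identity expressing $\mu(n)$ through a cubic and a sextic Gauss sum. There it is used to transfer information from cubic Gauss sums to $\mu$.

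We use it to treat $\mu(n)\gamma(n)$ as a sextic Gauss sum, whose sums have square-root cancellation (Proposition 1). We do not estimate the individual ternary sums. Instead we show that the one combination of them occurring in $\Lambda$ can be replaced by a Möbius sum, using identities (10) and (11). The zero-free half-plane then gives a power saving in the remaining bilinear sums.

## 2. Notation and quoted results

Summation variables are primary unless stated otherwise. We identify them with the ideals prime to $\lambda=\sqrt{-3}$. Classically [DR, §§1–2],
$$\gamma(n)^3=\mu(n)\frac n{|n|},\qquad\gamma(ab)=\gamma(a)\gamma(b)\overline{\chi_b(a)},\qquad\chi_a(b)=\chi_b(a).\tag{1}$$
Put
$$w(n)=\gamma(n)-c_*\mu^2(n)N(n)^{-1/6}.$$

We write $A\preceq B$ if $A\ll_\varepsilon X^\varepsilon B$ for every $\varepsilon>0$. All lengths and norms of moduli are $X^{O(1)}$. A *weight* is a smooth function $W$ supported in a fixed compact subinterval of $(0,\infty)$. We put $\|W\|=\max_{j\le J}\sup|W^{(j)}|$, where $J$ is a large absolute constant. For sequences, $\|\cdot\|$ is the $\ell^2$ norm.

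We use four results from the literature.

**(A) The zero-free half-plane** ([O2, Theorem 1.1]; [L] improves the constant). *No finite-order Hecke $L$-function over $\mathbb Q(\omega)$ vanishes in $\Re s>7/8$.*

Let $\chi$ be such a character, with modulus of norm at most $Q$. Littlewood's standard argument gives $L(s,\chi)^{\pm1}\ll(Q(2+|s|))^\varepsilon$ for $\Re s\ge7/8+\varepsilon$, away from a possible pole. Perron's formula gives the prime ideal theorem with error $O(y^{7/8+\varepsilon})$, and
$$\sum_{N(n)\le y}\mu(n)\chi(n)\preceq y^{7/8}.\tag{2}$$
If $\chi$ is nonprincipal, shifting to $\Re s=1/8-\varepsilon$ and using the functional equation gives
$$\sum_n\chi(n)\exp(-N(n)/y)\preceq y^{1/8}Q^{3/8}\qquad(y\ge1).\tag{3}$$
For $0\ne k\in\mathcal O$, the map $n\mapsto\chi_n(k)$ is a finite-order Hecke character modulo $9\operatorname{rad}(k)$. It is principal only if $k$ is a cube.

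**(B) The cubic large sieve** [HB, Theorem 2]. *For $c_n$ supported on squarefree $n$ with $N(n)\le L$,*
$$\sum_{N(h)\le P}\mu^2(h)\Big|\sum_nc_n\chi_n(h)\Big|^2\preceq\big(P+L+(PL)^{2/3}\big)\|c\|^2.$$

**(C) Kubota's cubic series** ([P1], [HBP], [DDDS, §6]). For squarefree primary $k$, let
$$\psi(k,s)=\sum_nN(n)^{-s-1/2}\sum_{x\bmod n}\chi_n(x)\check e(kx/n).$$
Let $\mathfrak d$ be the residue of $\sum\mu^2(n)N(n)^{-s}$ at $s=1$.

*The series $\psi(k,s)$ continues to $\Re s>1/2$, with polynomial growth in vertical strips. Its only pole there is simple, at $5/6$, with residue $c_*\mathfrak d\,\overline{\gamma(k)}N(k)^{-1/6}$. On $\Re s=1/2+\varepsilon$,*
$$\psi(k,s)\ll N(k)^{1/4}|s|,\qquad\sum_{N(k)\le R}\mu^2(k)|\psi(k,s)|^2\ll R^{1+\varepsilon}|s|^{O(1)}.\tag{4}$$
*For squarefree $r$, the series $f_r(s)=\sum_n\gamma(rn)N(n)^{-s}$ satisfies*
$$f_r(s)=\prod_{\varpi\mid r}\big(1-N(\varpi)^{1/2-3s}\big)^{-1}\sum_{dk=r}\mu(d)N(d)^{1/2-2s}\gamma(k)\psi(k,s).\tag{5}$$
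The mean square is [DDDS, Lemma 6.6], and (5) follows from [HBP, Lemma 3]. See also [DDH, §2].

**(D) Kubota's character** [K]. *Let $\Gamma(q)\subset SL_2(\mathcal O)$ be the principal congruence subgroup of level $q$. Then $\kappa\begin{pmatrix}a&b\\c&d\end{pmatrix}=(c/d)_6$ is a character of $\Gamma(36)$.*

## 3. Cubic Gauss sums twisted by the Möbius function

**Proposition 1.** *Let $\Psi:\mathcal O\to\mathbb C$ be periodic modulo a positive integer $q$, with $|\Psi|\le1$. For every weight $W$ and every $Y\ge1$,*
$$\sum_n\mu(n)\gamma(n)\Psi(n)W(N(n)/Y)\ll q^7Y^{1/2}\|W\|.$$

Sums of sextic Gauss sums are studied in [P3]. The case we need has a short direct proof, by the inner product formula for incomplete Eisenstein series.

*Proof.* **Step 1: reduction to $n\equiv1\pmod{q_0}$, where $q_0=6^6$.** By (1), inserting or removing a fixed squarefree factor coprime to the rest of $n$ changes $\mu(n)\gamma(n)$ by a periodic function of modulus one. Removing a factor $-2$ if necessary, we may assume that $n$ lies in an invertible class $v\bmod q_0$.

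Let $o$ be the order of $v$. Fix a product $m$ of $o-1$ distinct primes congruent to $v^{-1}$ modulo $q_0$, and split the sum according to $(n,m)$. If some $\varpi\mid m$ does not divide $n$, substitute $n'=\varpi n$. If $m\mid n$, substitute $n'=n/m$. In both cases $n'\equiv1\pmod{q_0}$, and $q,Y$ change by bounded factors. We may also assume $q_0\mid q$.

**Step 2: the identity.** For odd primary $n$, let $\gamma_j(n)$ be the normalized Gauss sum of $(\cdot/n)_6^j$, so that $\gamma_2=\gamma$. At a prime, the Hasse–Davenport duplication formula reads $\gamma_1\gamma_4=\overline{(4/\varpi)_6}\,\gamma_2\gamma_3$. Also $\gamma_4=\overline{\gamma_2}$. By the Chinese remainder theorem, $\gamma_1\gamma_2/\gamma_3$ is multiplicative on squarefree elements. Hence (1) gives, as in [O2, §4],
$$\gamma_1(n)\gamma(n)=\mu(n)\frac n{|n|}\,\overline{(4/n)_6}\,\gamma_3(n)\qquad(n\text{ squarefree}).$$

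The factor $\overline{(4/n)_6}\,\gamma_3(n)$ depends only on $n\bmod q_0$. This follows from cubic reciprocity and Hecke's reciprocity for quadratic Gauss sums [He, Ch. VIII]. Both $\gamma_1$ and $\gamma$ vanish on non-squarefree elements. After conjugating, it therefore suffices to prove
$$\sum_{d\equiv1\,(q_0)}\Psi(d)\,|d|\gamma_1(d)\,\frac{\bar d}{|d|}\,W(N(d)/Y)\ll q^7Y\|W\|.\tag{6}$$

**Step 3: an exact $L^2$ norm.** Let $G=SL_2(\mathbb C)$, $\Gamma=\Gamma(q)$ and $v_0=(0,1)$. The stabilizer $\Gamma_\infty$ of $v_0$ consists of the upper unipotent matrices in $\Gamma$, and $\kappa$ is trivial on it. Suppose $F\in C_c^\infty(\mathbb C^2\setminus\{0\})$ satisfies $F(\zeta v)=\zeta^{-1}F(v)$ for $|\zeta|=1$. Put
$$P_F(g)=\sum_{M\in\Gamma_\infty\backslash\Gamma}\kappa(M)F(v_0Mg).$$
This sum is locally finite and has compact support modulo $\Gamma$. Unfolding twice gives
$$\int_{\Gamma\backslash G}|P_F|^2=\int_{\Gamma_\infty\backslash G}|F(v_0g)|^2dg+\sum_M\overline{\kappa(M)}\int_GF(v_0g)\overline{F(v_0Mg)}\,dg,$$
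where $M$ runs over the double cosets $\Gamma_\infty M\Gamma_\infty$ with nonzero lower left entry.

For such $M$, the vectors $v_0$ and $v_0M$ form a basis. Choose $h\in G$ with $v_0h=\zeta v_0$ and $v_0Mh=\zeta^{-1}v_0M$. The substitution $g\mapsto hg$ multiplies the last integral by $\zeta^{-2}$, so that integral vanishes. Thus
$$\int_{\Gamma\backslash G}|P_F|^2\ll q^2\int_{\mathbb C^2}|F|^2.$$

**Step 4: a Fourier coefficient.** Fix $\phi\in C_c^\infty(\mathbb C)$ with $I=\int_{\mathbb C}\phi(x)\check e(-x/q_0)\,dx\ne0$. Take
$$F(c,d)=\phi(c/d)\frac{\bar d}{|d|}W(|d|^2/Y).$$
Derivatives for the right action of $G$ commute with scalar multiplication on $\mathbb C^2$. So Step 3 bounds the $L^2$ norm of every such derivative of $P_F$ of order at most $4$ by $O(qY\|W\|)$.

For a fixed compact set $\Omega\subset G$ and any $M_0\in SL_2(\mathcal O)$, the map $M_0\Omega\to\Gamma\backslash G$ has bounded multiplicity. Sobolev's inequality in dimension $6$ gives $P_F(M_0g)\ll qY\|W\|$ for bounded $g$.

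The coprime pairs $(c,d)\equiv(0,1)\pmod{q_0}$ are the bottom rows of $\Gamma(q_0)$. They split into at most $q^6$ sets $v_0\Gamma M_0$, and $\Psi(d)$ is constant on each. Take $g=\begin{pmatrix}1&0\\x&1\end{pmatrix}$. By (D), for bounded $x$,
$$\sum_{d\equiv1\,(q_0)}\Psi(d)\frac{\bar d}{|d|}W(N(d)/Y)\sum_{c\in q_0\mathcal O}\Big(\frac cd\Big)_6\phi\Big(\frac cd+x\Big)\ll q^7Y\|W\|.$$
Integrate against $\check e(-x/q_0)$ over $\mathbb C/q_0\mathcal O$. Since $q_0$ is a sixth power, the inner sum becomes $I|d|\gamma_1(d)$. This proves (6). ∎

## 4. Linear sums and large sieve inequalities

**Lemma 2.** *Let $1\le R,T\le X$.*

(a) *For any weights $W_r$ with $\|W_r\|\le1$,*
$$\sum_{N(r)\le R}\Big|\sum_nw(rn)W_r(N(rn)/X)\Big|\preceq(XR)^{1/2}.$$

(b) *For fixed $V\in C_c^\infty(\mathbb R)$,*
$$\sum_{N(r)\le R}\Big|\sum_n\gamma(rn)V\Big(T\log\frac{N(rn)}X\Big)\Big|\preceq\frac{X^{5/6}}T+X^{1/2}R^{3/4}T.$$

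*Proof.* Only squarefree $r$ contribute. Apply Mellin inversion and shift to $\Re s=1/2+\varepsilon$. By (5), the residue of $f_r$ at $5/6$ is
$$c_*\mathfrak d\,N(r)^{-1/6}\prod_{\varpi\mid r}(1+N(\varpi)^{-1})^{-1}.$$
This is also the residue of $c_*\sum_n\mu^2(rn)N(rn)^{-1/6}N(n)^{-s}$. The latter series has no other pole in $\Re s\ge1/2$, and it is $\preceq|s|^{O(1)}$ on the new line. So the poles cancel in (a). By (5), (4) and Cauchy's inequality, $\sum_{N(r)\le R}N(r)^{-1/2}|f_r(s)|\preceq R^{1/2}|s|^{O(1)}$ on that line. This proves (a).

In (b), the Mellin transform of $V(T\log x)$ is $O(T^{-1}(1+|s|/T)^{-3})$. The poles give the first term. The bound $f_r(s)\preceq N(r)^{1/4}|s|$ gives the second. ∎

Every nonzero $k\in\mathcal O$ can be written as
$$k=k_0h_1h_2^2,\qquad k_0=\omega^i\lambda^jm^3,\quad0\le i,j\le2,\quad m\in\mathcal O,\tag{7}$$
with $h_1,h_2$ primary and $h_1h_2$ squarefree. Suppose $N(k)\le Y$ and $H_i\le N(h_i)<2H_i$. Put $P=\max(H_1,H_2)$ and $p=\min(H_1,H_2)$. Then $Pp^2\le Y$, and there are $O((Y/Pp^2)^{1/3})$ choices of $k_0$. Since $\chi_n(h_2^2)=\overline{\chi_n(h_2)}$, the large sieve applies to either $h_1$ or $h_2$.

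**Lemma 3.** *Let $D(k)=\sum_{N(n)\le L}c_n\chi_n(k)$, which we call a polynomial of length $L$.*

(a) *If $c_n$ is supported on squarefree $n$, then*
$$\sum_{k\in\mathcal O,\ 0<N(k)\le Y}|D(k)|^2\preceq\big(Y+Y^{1/3}L+(YL)^{2/3}\big)\|c\|^2.$$

(b) *If $c_n\preceq1$ is supported on $n$ whose powerful part has norm at least $Z\ge1$, then*
$$\sum_{N(h)\le P}\mu^2(h)|D(h)|^2\preceq L\big(P+L+(PL/Z)^{2/3}\big).$$

(c) *Let $c_n\preceq1$. Let $\mathcal H$ be a set of $R$ elements $h_1h_2^2$, with $h_1h_2$ squarefree of norm at most $Q$. Then*
$$\sum_{h\in\mathcal H}|D(h)|^2\preceq L\big(L+RL^{1/8}Q^{3/4}\big).$$

*Proof.* (a) In (7), fix $k_0$ and the shorter of $h_1,h_2$. There are $O((Yp/P)^{1/3})$ choices. Apply (B) to the longer variable, and use $p\le P$ and $Pp^2\le Y$.

(b) Fix the powerful part $n_2$ of $n$ and apply (B). Then use Minkowski's inequality and $\sum_{n_2}N(n_2)^{-1/2}\preceq1$.

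(c) This is the Halász–Montgomery argument. Consider the Gram matrix $\sum_n\chi_n(h)\overline{\chi_n(h')}\exp(-N(n)/L)$. Its diagonal entries are $O(L)$. By (3), its other entries are $\preceq L^{1/8}Q^{3/4}$. Bound its norm by the largest absolute row sum, and use duality. ∎

## 5. Poisson summation

The next lemma adapts a computation of [HB] and [DR] to thin annuli. For $\beta$ supported on squarefree elements, put
$$F_g(k,t)=\sum_n\beta_{gn}N(gn)^{it}\chi_n(k).$$

**Lemma 4.** *Let $T\ge1$, and let $\beta$ be supported on squarefree $b$ with $|\log(N(b)/B)|\ll1/T$. Put*
$$\mathcal S=\sum_{|\log(N(a)/A)|\ll1/T}\Big|\sum_b\beta_b\gamma(b)\overline{\chi_b(a)}\Big|^2.$$
*Then for any fixed $C\ge2$,*
$$\mathcal S\ll\frac AT\|\beta\|^2+\sum_{d,f}\sum_{e\mid d}\mathcal S_{d,e,f},$$
*where*
$$\mathcal S_{d,e,f}=\frac{AN(d)}{BTN(e)}\int_{\mathbb R}\sum_{0\ne h\in\mathcal O}K\Big(\frac{N(h)}{H_{d,e}}\Big)\big|F_{df}(h(\lambda de)^2,\xi T)\big|^2\frac{d\xi}{(1+|\xi|)^{10}},$$
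$$H_{d,e}=\frac{B^2N(e)}{AN(d)^2},\qquad K(y)=(1+y)^{-1/4}(1+y/T^2)^{-C}.$$

*Proof.* Extend the sum to all $a\in\mathcal O$, with a nonnegative majorant $\Phi(a)=V(T\log(N(a)/A))$, where $V\in C_c^\infty(\mathbb R)$. Expand the square and write $b_i=dm_i$ with $(m_1,m_2)=1$.

The character $\chi=\overline{\chi_{m_1}}\chi_{m_2}$ is primitive modulo $q=m_1m_2$. By cubic reciprocity, its Gauss sum is $|q|\overline{\gamma(m_1)}\gamma(m_2)$. By (1), $\gamma(b_1)\overline{\gamma(b_2)}=\gamma(m_1)\overline{\gamma(m_2)}\chi(d)$.

Detect $(a,d)=1$ by $\sum_{e\mid(a,d)}\mu(e)$, and apply Poisson summation. The Gauss sums cancel, and the coefficient of $\beta_{b_1}\overline{\beta_{b_2}}$ is
$$\sum_{e\mid d}\frac{\mu(e)}{N(e)|q|}\sum_{h\in\mathcal O}\overline\chi\big(h(\lambda de)^2\big)\,\widehat\Phi\Big(\frac h{\lambda eq}\Big),$$
where
$$\widehat\Phi(y)=\frac{2\pi A}{\sqrt3\,T}\int V(v)\exp(v/T)\,J_0\big(4\pi|y|\sqrt A\exp(v/2T)\big)\,dv.$$
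The term $h=0$ occurs only for $b_1=b_2$, and contributes $O(A\|\beta\|^2/T)$.

For $h\ne0$, put $x=4\pi(N(h)/3H_{d,e})^{1/2}$ and $\tau=T\log(N(b_1b_2)/B^2)$. Then $\tau=O(1)$ and $|q|^{-1}=N(d)B^{-1}\exp(-\tau/2T)$. The last integral equals
$$\int V(v+\tau)\exp((v+\tau)/T)\,J_0(x\exp(v/2T))\,dv.$$
By the asymptotic expansion of $J_0$ and integration by parts, this and each of its $\tau$-derivatives is $O((1+x)^{-1/2}(1+x/T)^{-2C})$.

Insert a fixed cutoff in $\tau$ and apply Fourier inversion. This separates $b_1$ from $b_2$ through the factor $N(b_1b_2)^{i\xi T}$, with density $O(K(N(h)/H_{d,e})(1+|\xi|)^{-10})$. Finally, detect $(m_1,m_2)=1$ by $\sum_{f\mid(m_1,m_2)}\mu(f)$ and use $2|z_1z_2|\le|z_1|^2+|z_2|^2$. ∎

Apply Lemma 3(a) in dyadic ranges of $N(h)$, with $L\asymp B/N(df)$ and $H=H_{d,e}$. The sum over $h$ is
$$\preceq\big(HT^{3/2}+H^{1/3}LT^{1/6}+(HL)^{2/3}T^{5/6}\big)\sum_{df\mid b}|\beta_b|^2.$$
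If $B\ll A$, then $A^{1/3}B\ll(AB)^{2/3}$, and hence
$$\mathcal S_{d,e,f}\preceq\Big(BT^{1/2}+\frac{(AB)^{2/3}}{T^{1/6}N(df)^{2/3}}\Big)\sum_{df\mid b}|\beta_b|^2.\tag{8}$$

**Proposition 5.** *Let $1\le T\le X^{1/4}$, $AB\asymp X$ and $A,B\gg X^{1/3}T^{-5/6}$. Let $\alpha,\beta\preceq1$ be supported on norms $\asymp A$ and $\asymp B$ respectively. For fixed $V\in C_c^\infty(\mathbb R)$,*
$$\sum_{a,b}\alpha_a\beta_b\gamma(ab)V\Big(T\log\frac{N(ab)}X\Big)\preceq X^{5/6}T^{-1/12}.$$

*Proof.* We may assume that $B\le A$ and that $b$ is squarefree. Split the variables according to $\lfloor T\log N(a)\rfloor$ and $\lfloor T\log N(b)\rfloor$. Each piece of either variable meets $O(1)$ pieces of the other.

For each such pair, separate the variables by Fourier inversion of $V$. Then use (1), Cauchy's inequality, Lemma 4 and (8). Summing over the pairs by Cauchy's inequality gives
$$\preceq\|\alpha\|\|\beta\|\big(A/T+BT^{1/2}+X^{2/3}T^{-1/6}\big)^{1/2}.$$
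The last term dominates under our hypotheses, and $\|\alpha\|\|\beta\|\preceq X^{1/2}$. ∎

## 6. Bilinear sums with a Möbius factor

For $T=1$, Proposition 5 saves nothing. We now obtain a saving for the coefficients that we need. Put
$$U=X^{1/100},\qquad x_0=\tfrac13+\tfrac1{400},\qquad\eta=10^{-7}.$$
Let $\iota$ be the identity for Dirichlet convolution, and let subscripts denote truncation by norm. Define
$$\rho=\iota-1*\mu_{\le U}=1*\mu_{>U}.$$

A *block of length $L\ge1$* is a sequence $\preceq1$ supported on norms $\asymp L$. A *$\rho$-block* is one of the form $\rho(n)V(N(n)/L)$, with $V$ a fixed weight. Throughout this section,
$$\beta=\mu^2\cdot(\varphi_1*\dots*\varphi_\nu),\qquad X^{x_0}\ll B:=L_1\cdots L_\nu\ll X^{1/2}.\tag{9}$$
Here $\nu=O(1)$, the $\varphi_i$ are blocks of lengths $L_i\ll X^{0.35}$, and $\varphi_1$ is a $\rho$-block. Note that $F_g=0$ unless $g$ is squarefree.

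**Lemma 6.** *For $k\ne0$, we have $F_g(k,t)\preceq(1+|t|)BX^{-1/800}$.*

*Proof.* Write $gn=mlb'$, where $ml$ is the variable of $\varphi_1$ and $m$ carries $\mu_{>U}$. Fix $l,b'$ with $lb'$ squarefree. Then $m=g_1m'$, where $g_1=g/(g,lb')$.

The sum over $m'$ has coefficient $\mu(m')\chi_{m'}(k(g_1lb')^3)$. This is multiplied by a function of $N(m')$ of total variation $O(1+|t|)$, supported on $N(m')\ll L_1/N(l)$. By (2), the sum is $\preceq(1+|t|)(L_1/N(l))^{7/8}$. Summing over $N(l)\ll L_1/U$ and $N(b')\ll B/L_1$ gives $(1+|t|)BU^{-1/8}$. ∎

**Lemma 7.** *Let $D_1,D_2$ be polynomials with coefficients $\preceq1$ and lengths $O(B^{x_1})$, $O(B^{x_2})$. Suppose that $x_1+x_2=1$ and $0.29\le x_i\le0.71$. If $P\ll BX^\eta$, then*
$$\sum_{N(h)\le P}\mu^2(h)|D_1(h)D_2(h)|^2\preceq X^\eta B^{7/3-1/5000}.$$

*Proof.* Values with $|D_1D_2|\le B^{1/2}$ contribute $O(X^\eta B^2)$. Split the others into $O(\log X)$ sets, on each of which $|D_1D_2|\asymp B^\sigma$ and one fixed factor $D_i$ satisfies $|D_i|\gg B^{x_i\sigma}$. Let $R$ be the size of such a set. Put $x=x_i$ and $u=5/3-2\sigma$. We must show that
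$$R\preceq X^\eta B^{2/3+u-1/5000}.$$

*Suppose $u\le0.02$.* Use the polynomial $D_1D_2D_i$ if $x\ge0.45$, and $D_1D_2D_i^2$ otherwise. It has length $O(B^y)$ with $1.45\le y\le1.9$, and its values are $\gg B^{y\sigma}$. Lemma 3(c) gives
$$RB^{2y\sigma}\preceq B^{2y}+RX^\eta B^{9y/8+3/4}.$$
Since $2y\sigma-9y/8=y(13/24-u)>0.756$, the last term can be absorbed. Trivially $u\ge-1/3-o(1)$. So
$$R\preceq B^{1.9(1/3+u)}\le B^{u+0.652},$$
which suffices.

*Suppose $u>0.02$.* Use $D_i$ if $x\ge0.495$, and $D_i^2$ otherwise. Its length is $O(B^y)$ with $y=x$ or $y=2x$, so $y<1$. Lemma 3(b) with $Z=1$ gives
$$R\preceq X^\eta B^{yu+\max(1-2y/3,\ 2/3)}.$$
In the first case the exponent is at most $0.71u+0.67\le u+0.6642$. In the second case $0.58\le y\le0.99$, and the exponent is at most $0.99u+2/3\le u+2/3-1/5000$. ∎

**Lemma 8.** *If $N(g)\le X^\eta$ and $1\le Y\le B^3X^{\eta-1}$, then*
$$\sum_{k\in\mathcal O,\ 0<N(k)\le Y}|F_g(k,t)|^2\preceq(1+|t|)^2Y^{1/3}B^2X^{-\eta/3}.$$

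*Proof.* Use (7), and put $Q=Pp$. Note that $Pp^2\le Y\ll BX^\eta$. For fixed $k_0,H_1,H_2$, it suffices to prove that
$$E:=\frac{\sum_{h_1,h_2}|F_g(k_0h_1h_2^2,t)|^2}{(1+|t|)^2(Pp^2)^{1/3}B^2}\preceq X^{-\eta/3}.$$
The following four cases cover all possibilities.

*Case 1: $P\le X^{1/2000}$.* Lemma 6 gives $E\preceq QX^{-1/400}\le X^{-3/2000}$.

*Case 2: $X^{1/2000}<P\le pX^\eta$.* Here $Q\le p^2X^\eta$ and $p^3\ll BX^\eta$. Lemma 3(c) gives
$$E\preceq P^{-1/3}+Q^{7/4}p^{-1}B^{-7/8}\ll X^{-1/6000}+X^{3\eta}B^{-1/24}.$$

*Case 3: $P>pX^\eta$ and $Q\le BX^{-\eta}$.* Lemma 3(b), applied to the longer variable, gives
$$E\preceq Q^{2/3}/B+(p/P)^{1/3}+(Q/B)^{1/3}\ll X^{-\eta/3}.$$

*Case 4: $Q>BX^{-\eta}$.* Then $p=Pp^2/Q\ll X^{2\eta}$. Also $Q\le Y$ forces $B>X^{1/2-\eta}$. Let $\mathcal M$ be the sum of $|F_g|^2$ over the longer variable, maximized over the shorter one. Then $E\ll X^{2\eta}\mathcal MB^{-7/3}$.

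Every $L_i$ is $O(B^{0.701})$. So the blocks can be grouped into two convolutions $\varphi',\varphi''$, each of length between $B^{0.29}$ and $B^{0.71}$. To see this, take a single block of length at least $B^{0.29}$ if there is one. Otherwise add blocks until that length is reached.

Detecting coprimality of the two factors gives
$$F_g(k,t)=\sum_{g'g''=g}\sum_e\mu(e)D'_{g',e}(k)D''_{g'',e}(k),$$
where
$$D'_{g',e}(k)=\sum_{n:\ e\mid g'n}\mu^2(g'n)\varphi'(g'n)N(g'n)^{it}\chi_n(k),$$
and $D''$ is defined likewise.

Put $Z=B^{1/100000}$. Apply Lemma 7 to each term with $N(e)\le Z$. The remaining terms form one polynomial of length $O(B)$ with coefficients $\preceq1$. Each of its indices is divisible by $(e/(e,g))^2$ for some $N(e)>Z$. So its powerful part has norm at least $Z^2X^{-2\eta}\ge Z$, and Lemma 3(b) applies. Altogether
$$\mathcal M\preceq X^\eta B^{7/3}\big(Z^2B^{-1/5000}+Z^{-2/3}\big).$$
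Hence $E\preceq X^{3\eta}Z^{-2/3}\le X^{-\eta/3}$. ∎

**Proposition 9.** *Let $\beta$ be as in (9), and let $\alpha\preceq1$ be supported on norms $\asymp A=X/B$. For every weight $W$,*
$$\sum_{a,b}\alpha_a\beta_b\,w(ab)W(N(ab)/X)\preceq\|W\|X^{5/6-\eta/60}.$$

*Proof.* First consider the term $c_*\mu^2(ab)N(ab)^{-1/6}$ of $w(ab)$. Apply Mellin inversion to $x^{-1/6}W(x)$. The sum over $b$ becomes $F_1(a^3,t)$. By Lemma 6, this term contributes $\preceq\|W\|X^{5/6-1/800}$.

For the term $\gamma(ab)$, apply Mellin inversion and Cauchy's inequality. It suffices to show that
$$\mathcal S\preceq(1+|t|)^2BX^{2/3-\eta/30},$$
where $\mathcal S$ is the sum in Lemma 4 with $T=1$ and coefficients $\beta_bN(b)^{it}$.

The diagonal term is $\preceq AB\ll BX^{2/3-1/400}$. Put $M=X^{\eta/20}$. By (8) and $\sum_{df\mid b}|\beta_b|^2\preceq B/N(df)$, the terms with $N(df)>M$ contribute
$$\preceq B^2+BX^{2/3}M^{-2/3},$$
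which is acceptable.

There are $\preceq M$ triples $(d,e,f)$ with $N(df)\le M$. For these, $N(d)/N(e)\le M$ and $H_{d,e}\le B^3/X$. Taking $C$ large, we may discard the terms with $N(h)>MB^3/X$. Then $k=h(\lambda de)^2$ has norm at most $Y=9M^5B^3/X$. By Lemma 8, these triples contribute
$$\preceq(1+|t|)^2\frac ABM^2Y^{1/3}B^2X^{-\eta/3}\ll(1+|t|)^2BX^{2/3-3\eta/20}.\qquad∎$$

## 7. The smooth sum over primes

**Proposition 10.** *For every weight $W$ and every $X\ge1$,*
$$\sum_n\Lambda(n)w(n)W(N(n)/X)\ll\|W\|X^{5/6-\delta_1},\qquad\delta_1=10^{-9}.$$

*Proof.* We may assume that $X$ is large.

**Two identities.** Let $(\partial f)(n)=f(n)\log N(n)$. This is a derivation for convolution. Put
$$\theta=\iota-1_{\le U}*\mu_{\le U},\qquad\theta'=\theta*\partial\mu_{\le U},\qquad\Omega=\sum_{j\ge0}\rho^{*j}.$$
The function $\rho$ vanishes on norms at most $U$. The functions $\theta,\theta'$ are supported on norms in $(U,U^3]$.

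Since $\Omega$ is the inverse of $\iota-\rho=1*\mu_{\le U}$, we have $\mu=\mu_{\le U}*\Omega$. Therefore
$$\Lambda=\partial1*\mu_{\le U}*\Omega=-\partial\rho*\Omega-1*\partial\mu_{\le U}*\Omega.$$
Also $1*\Omega=1*\Omega*(1_{\le U}*\mu_{\le U}+\theta)=1_{\le U}+1*\theta*\Omega$. Hence
$$\Lambda=-\sum_{j\ge1}\frac1j\partial(\rho^{*j})-1*\theta'*\Omega-1_{\le U}*\partial\mu_{\le U}.\tag{10}$$

The term $j=3$ contains the problematic ternary sums. We eliminate it using $\mu*1_{\le U}=(\iota-\theta)*\Omega$, which we write as
$$\rho^{*3}=\mu*1_{\le U}-\sum_{j\ne3}\rho^{*j}+\theta*\Omega.\tag{11}$$

The last term of (10) vanishes on norms $\asymp X$. The factor $\log N(n)$ in $\partial(\rho^{*j})$ can be absorbed in $W$ at the cost of $\log X$. Since $\eta/60>\delta_1$, it suffices to prove
$$\sum_nf(n)w(n)W(N(n)/X)\preceq\|W\|X^{5/6-\eta/60}$$
for $f=\mu*1_{\le U}$ and for
$$f=\rho^{*j}\ \ (j\ne3),\qquad f=\theta*\rho^{*j},\qquad f=1*\theta'*\rho^{*j},\tag{12}$$
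where $0\le j\le100$.

**The Möbius term.** By (1), $\mu(n)\gamma(rn)=\gamma(r)\mu(n)\gamma(n)\overline{\chi_r(n)}$. Apply Proposition 1 with $q=N(r)$, and sum over $N(r)\le U$. The contribution of $\gamma$ is $O(U^8X^{1/2}\|W\|)$. By (2), the other term of $w$ contributes $\preceq UX^{7/8-1/6}\|W\|$. Both are acceptable.

**The terms (12).** Split each factor into blocks by a smooth dyadic partition of unity. We may assume that the product $X'$ of the lengths is $\asymp X$. Write the lengths as powers of $X'$, with the following exponents:

* $x_1\ge\dots\ge x_j\ge0.009$ for the $\rho$-blocks;
* $z\in[0.009,0.04]$ for the block from $\theta$ or $\theta'$;
* $y\ge0$ for the block from $1$.

An absent factor has exponent $0$, so $z=0$ implies $y=0$. The exponents sum to $1$.

If $y\ge x_0$, Lemma 2(a) applies with $R\ll X^{2/3-1/400}$. It gives $\preceq\|W\|X^{5/6-1/800}$.

If $x_1>0.35$, write $\rho=-1*\mu_{\le U}$ in that block. Lemma 2(a) applies with $R\ll X^{0.66}$, and gives $\preceq\|W\|X^{0.83}$. In both applications the dyadic cutoff is absorbed in $W_r$.

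Now assume $y<x_0$ and $x_1\le0.35$. Then $j\ge2$. If $z=0$ then $j\ge3$, and so $j\ge4$, because $j=3$ has been excluded.

We claim that some subsum of the exponents lies in $[x_0,1-x_0]$, includes $x_1$, and omits $x_2$. Consider the partial sums of
$$(x_1+z),\ x_3,\ x_4,\ \dots,\ x_j,$$
and let $\sigma$ be the first that is at least $x_0$.

* If $x_1+z\ge x_0$, then $\sigma\le0.39$.
* Suppose $x_1+z<x_0$ and $z>0$. Then every $x_i$ is less than $x_0-0.009$. The full sum is $1-y-x_2>1-2x_0+0.009>x_0$, so $\sigma$ exists. Moreover $\sigma<2x_0-0.009<1-x_0$.
* Suppose $x_1<x_0$ and $z=0$. The full sum is $1-x_2>x_0$, so $\sigma$ exists. If $\sigma>1-x_0$, the last term added exceeds $1-2x_0$. Then so do $x_1,x_2,x_3$, which forces $\sigma=x_1+x_3$. Hence $x_1+x_2+x_3>2-3x_0=0.9925$, contradicting $x_4\ge0.009$.

This proves the claim. Both the subsum and its complement contain a $\rho$-block, and one of them lies in $[x_0,1/2]$. Since $w$ is supported on squarefree elements, that one gives a sequence $\beta$ of the form (9). Proposition 9 completes the proof. ∎

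## 8. Proof of the Theorem

We first show that, for fixed $V\in C_c^\infty(\mathbb R)$ and $1\le T\le X^{2/11}$,
$$\sum_n\Lambda(n)\gamma(n)V\Big(T\log\frac{N(n)}X\Big)\preceq X^{5/6}T^{-1/12}.\tag{13}$$

Put $R=X^{1/3}T^{-5/6}$. On norms exceeding $R$, Vaughan's identity reads
$$\Lambda=\mu_{\le R}*\partial1-(\mu_{\le R}*\Lambda_{\le R})*1+\mu_{>R}*(\Lambda_{>R}*1).$$

Consider the first term, together with the part of the second in which the bracketed variable has norm at most $R$. Apply Lemma 2(b) to $V(v)$ and to $vV(v)$. These terms contribute
$$\preceq X^{5/6}T^{-1}+X^{3/4}T^{3/8}\ll X^{5/6}T^{-1/12},$$
because $T\le X^{2/11}$.

In all remaining terms both variables have norm $\gg R$, since $X/R^2\ge R$. Proposition 5 applies after a dyadic subdivision. This proves (13).

Fix a smooth function $\phi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Put
$$S(T)=\sum_n\Lambda(n)\gamma(n)\phi\Big(T\log\frac{N(n)}X\Big),\qquad T_0=X^{\delta_1/(2J)}.$$
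A smooth dyadic partition of $S(T_0)$ produces weights with $\|W\|\ll T_0^J$. Proposition 10 and the prime ideal theorem from (A) give
$$S(T_0)-\frac65c_*X^{5/6}\preceq X^{5/6-\delta_1/2}+X^{5/6}T_0^{-1}+X^{17/24}.$$

The function $\phi(2v)-\phi(v)$ has compact support. So (13) gives $S(2T)-S(T)\preceq X^{5/6}T^{-1/12}$. Double $T$ from $T_0$ until it reaches a value $T_1\in(X^{2/11}/2,\,X^{2/11}]$. Then
$$S(T_1)-S(T_0)\preceq X^{5/6}T_0^{-1/12}.$$

Finally, $\gamma$ vanishes on higher prime powers. Hence, by the trivial bound,
$$S(T_1)-\sum_{N(\varpi)\le X}\gamma(\varpi)\log N(\varpi)\preceq X/T_1\ll X^{9/11}.$$
Since $9/11<5/6$, the Theorem follows with $\delta=\delta_1/(25J)$. ∎
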